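\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cp}{{\mathbb C}{\mathbb P}}
\newcommand{\dd}{\partial}
\newcommand{\sm}{\smallsetminus}
\newcommand{\Min}{\operatorname{Min}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{exa}[lem]{Example}
\newtheorem{que}[lem]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[lem]{Remark}

\begin{document}
\title{Three-manifolds that are Lagrangian in toric threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The paper studies which closed 3-manifolds occur as Lagrangian submanifolds of toric symplectic 6-manifolds. Every 3-manifold with a fixed point free circle action occurs, and so does every 3-manifold containing a one-sided torus. In particular the Poincar\'e sphere occurs, which answers a question of Mikhalkin.

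Among non-positively curved 3-manifolds with no Klein bottle subgroup nothing else occurs, even in uniruled 6-manifolds. For 3-manifolds glued from hyperbolic pieces we also determine which ones embed to $\C^3$, and with which Maslov classes.
\end{abstract}
\maketitle

\section{Some background material}
\subsection{Toric and uniruled six-manifolds}
Our 3-manifolds are connected and need not be orientable. A closed 3-manifold $L$ is {\em Lagrangian in $X$} if it admits a Lagrangian embedding to $X$. The Maslov index of a disk with boundary on $L$ is odd exactly when the boundary reverses the orientation of $L$. For $X=\C^3$ this index depends only on the boundary. It defines the {\em Maslov class} $\mu\in H^1(L;\Z)$, an integer lift of $w_1(L)$.

A Delzant polytope in $\R^3$ defines a closed toric symplectic 6-manifold, and a simple rational polytope defines a toric orbifold. We use two standard properties.
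\begin{itemize}
\item[(T1)] A sufficiently small closed perturbation of a toric symplectic form is isotopic to a toric form. Indeed, nearby cohomology classes contain nearby toric forms, and Moser's argument applies.
\item[(T2)] Toric singularities are resolved by star subdivisions of the fan \cite[Section 11.1]{CLS}. These correspond to arbitrarily small truncations of the singular faces of the polytope. Nothing changes over the rest of the polytope.
\end{itemize}

\begin{defn}
A closed symplectic manifold is {\em uniruled} if it has a non-zero genus 0 Gromov--Witten invariant, in a class $A\neq0$, where one insertion is a point and the other insertions have even degree.
\end{defn}
Uniruled projective manifolds satisfy this definition by the theorem of Koll\'ar and Ruan \cite{Ko2,Ru}. Hence so do closed toric manifolds.

\subsection{Tori in three-manifolds}
An embedded torus $T\subset L$ is {\em one-sided} if $w_1(L)|_T\neq0$. In this case take any basis $c,f$ of $\pi_1(T)$ such that $c$ reverses the orientation of $L$ and $f$ preserves it. A neighborhood of $T$ is the product of a M\"obius band with core $c$ and the circle $f$.

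\begin{lem}\label{l-action}
Let $M$ be a compact non-orientable 3-manifold whose boundary is empty or consists of tori. If $M$ has a circle action without fixed points then it contains a one-sided torus.
\end{lem}
\begin{proof}
We may assume that the action is effective. Suppose that the stabilizer of some orbit acts on its normal plane by a reflection. Such an orbit cannot lie on a boundary torus. Hence these orbits form closed one-sided surfaces which are principal circle bundles, that is, tori. If there is no such orbit then the orbit space is a non-orientable surface. We take the preimage of a one-sided simple curve that misses the exceptional orbits.
\end{proof}

A manifold is called {\em Seifert} if it is foliated by circles, as in \cite{Sc}. Suppose that $L$ is closed, has a metric of non-positive sectional curvature, and is not Seifert. We use the following two facts, see \cite{Sc,Bo,LS}.
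\begin{itemize}
\item[(D1)] The centralizer of each non-trivial element of $\pi_1(L)$ has infinite index.
\item[(D2)] The manifold $L$ is cut into hyperbolic and Seifert {\em pieces} by disjoint $\pi_1$-injective tori and Klein bottles, one-sided or two-sided. Every subgroup $\Z^2\subset\pi_1(L)$ is conjugate into the group of a cutting surface or of a Seifert piece.
\end{itemize}
Such a decomposition into pieces exists for every closed aspherical 3-manifold. If at least one piece is hyperbolic then the manifold has a metric of non-positive curvature \cite{Le}.

\subsection{Two $h$-principles}
\begin{thm}[Gromov, Lees, see \cite{Gr,EMi}]\label{t-gl}
Let $P$ be a compact manifold of dimension at most 3, and let $u:P\to X$ be a map to a symplectic 6-manifold which is an isotropic immersion near $\dd P$. Suppose that $[u^*\omega]=0$ in $H^2(P,\dd P;\R)$. Suppose also that $du$ extends from a neighborhood of $\dd P$ to a monomorphism $F:TP\to u^*TX$ with isotropic image. Then $(u,F)$ is homotopic, relative to a neighborhood of $\dd P$, to an isotropic immersion and its differential.
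\end{thm}

A Legendrian surface is {\em loose} \cite{Mu} if it contains the product of a stabilized Legendrian arc and an interval, in a chart that is sufficiently large in the cotangent direction of the interval.

\begin{thm}[Eliashberg and Murphy \cite{EMu}]\label{t-em}
Let $X$ be a simply connected symplectic 6-manifold with a negative Liouville end. Let $u$ be a proper Lagrangian immersion of a connected 3-manifold which, outside of a compact set, is the cone over a loose Legendrian surface in that end. Suppose that $u$ is self-transverse with an even number of double points, and that the complement of its image contains arbitrarily large symplectic balls. Then a compactly supported Hamiltonian regular homotopy connects $u$ to an embedding.
\end{thm}

\section{Main results}
Mikhalkin \cite{Mi} associates Lagrangian graph manifolds to tropical curves in the moment polytopes of toric threefolds. He asks whether the Poincar\'e sphere is Lagrangian in a smooth toric manifold. We treat the general problem of deciding which 3-manifolds are.

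\begin{theorem}\label{main}
Let $L$ be a closed aspherical 3-manifold.
\begin{itemize}
\item[(a)] Suppose that $L$ is Seifert or has a metric of non-positive curvature, and that $\pi_1(L)$ does not contain the Klein bottle group. Then the following conditions are equivalent.
\begin{itemize}
\item[(i)] $L$ is Lagrangian in a closed toric 6-manifold.
\item[(ii)] $L$ is Lagrangian in a uniruled 6-manifold.
\item[(iii)] $L$ has a circle action without fixed points, or contains a one-sided torus.
\end{itemize}
\item[(b)] Suppose that all pieces of $L$ are hyperbolic. A class $\mu\in H^1(L;\Z)$ is the Maslov class of a Lagrangian embedding $L\subset\C^3$ if and only if $\mu$ lifts $w_1(L)$ and $\mu:\pi_1(T)\to\Z$ is onto for some embedded torus $T\subset L$.
\end{itemize}
\end{theorem}

Each half of this theorem holds under weaker assumptions. The existence half needs no assumption on $\pi_1(L)$.

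\begin{theorem}\label{toric}
A closed 3-manifold $L$ is Lagrangian in a closed toric 6-manifold in each of the following cases.
\begin{itemize}
\item[(a)] $L$ has a circle action without fixed points.
\item[(b)] $L$ contains a one-sided torus.
\end{itemize}
In case (b) the ambient manifold can be taken to be $(\cp^2\#2\overline{\cp^2})\times\cp^1$, with a toric form depending on $L$.
\end{theorem}

\begin{theorem}\label{affine}
Let $L$ be a closed 3-manifold and let $\mu\in H^1(L;\Z)$ be a lift of $w_1(L)$. If $\mu$ is onto on some embedded torus then $L$ has a Lagrangian embedding to $\C^3$ with Maslov class $\mu$.
\end{theorem}

\begin{theorem}\label{obstr}
Let $L$ be a closed 3-manifold of non-positive curvature which is not Seifert. If $L$ is Lagrangian in a uniruled 6-manifold then some subgroup $\Z^2\subset\pi_1(L)$ contains an orientation-reversing element. If $L$ is Lagrangian in $\C^3$ then the Maslov class is onto on some subgroup $\Z^2$.
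\end{theorem}

These three theorems are proved in sections \ref{s-circle}, \ref{s-torus} and \ref{s-obstr}. Here we deduce the first theorem from them.

\begin{proof}[Proof of Theorem \ref{main}]
In part (a), (iii) implies (i) by Theorem \ref{toric}, and (i) implies (ii). Assume (ii).

An element that reverses the fiber of an aspherical Seifert manifold generates, together with the fiber, a Klein bottle group. Hence in $L$, or in any Seifert piece of $L$, the fibers can be oriented coherently. They are then the orbits of a circle action without fixed points. This settles the case when $L$ is Seifert.

Otherwise Theorem \ref{obstr} gives a subgroup $\Z^2$ with an orientation-reversing element. All cutting surfaces are tori. By (D2), either one of them is one-sided, or some Seifert piece is non-orientable. In the latter case Lemma \ref{l-action} applies to this piece.

In part (b), sufficiency is Theorem \ref{affine}. For necessity, Theorem \ref{obstr} and (D2) give a cutting surface whose group contains a subgroup $\Z^2$ on which $\mu$ is onto. This surface is not a Klein bottle. Indeed, every $\Z^2$ in $\langle a,b\ |\ aba^{-1}=b^{-1}\rangle$ lies in $\langle a^2,b\rangle$, and every integer class is even on that subgroup.
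\end{proof}

\begin{rmk}
Viterbo and Eliashberg proved that a negatively curved manifold is not Lagrangian in a uniruled manifold \cite[Theorem 1.7.5]{EGH}. Mangolte and Welschinger \cite{MW} studied Sol manifolds. By Fukaya \cite{Fu} and Irie \cite{Ir}, the prime orientable Lagrangians in $\C^3$ are exactly the products of a circle and a surface. For $L\subset\cp^n$ of non-positive curvature, Cieliebak and Mohnke \cite{CM} found disks of Maslov index 1 or 2. The proof of Theorem \ref{obstr} uses the neck-stretching method of \cite{EGH,CM}. Its new ingredient is Lemma \ref{l-reeb}, which controls the Reeb orbits in the presence of flats.
\end{rmk}

\begin{rmk}
Ekholm, Eliashberg, Murphy and Smith \cite{EEMS} embedded $N\#(S^1\times S^2)$ to $\C^3$ for every closed orientable $N$. The closest predecessor of Theorem \ref{affine} is due to Yoshiyasu \cite{Yo}. He showed that any compact orientable 3-manifold bounded by a torus becomes Lagrangian in $\C^3$ after attaching the product of a circle and a punctured Klein bottle. Like us, he applied Theorem \ref{t-em} to a loose torus. His piece fills this torus and has two cross-caps. We use a single cross-cap, at the price of a non-exact deformation of the rest of $L$. This is what makes the construction match the obstruction.
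\end{rmk}

\begin{rmk}
Koll\'ar \cite{Ko} restricted the topology of orientable real uniruled threefolds. Real components are Lagrangian, so Theorem \ref{obstr} restricts the non-orientable ones as well. Huisman and Mangolte \cite{HM} realized all orientable Seifert manifolds as real components of uniruled threefolds. If the threefold is fibered by rational curves over a rational surface and its real part is orientable, then there are at most four multiple fibers \cite{CaM}. Theorem \ref{toric} shows that Lagrangians in toric threefolds obey no such bound.
\end{rmk}

\section{Examples}
\begin{exa}[The Poincar\'e sphere]
The Poincar\'e sphere has a circle action without fixed points, with exceptional orbits of orders 2, 3 and 5. By Theorem \ref{toric} it is Lagrangian in a smooth closed toric threefold. This answers the question from \cite{Mi}. The same holds for all spherical space forms of dimension 3, and for all Seifert integer homology spheres.
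\end{exa}

\begin{exa}[Three manifolds associated to a knot]
Let $P$ be the exterior of a hyperbolic knot in $S^3$, with meridian $m$ and longitude $l$. For $s\in\{m,m+l,l\}$ let $L_s$ be the quotient of $P$ by the translation of $\dd P$ by $s/2$. It is a closed aspherical manifold with one hyperbolic piece, and the image of $\dd P$ is a one-sided torus.

For $s=m$ and $s=m+l$, twice the linking number with the knot extends to a generator $\mu$ of $H^1(L_s;\Z)$, and $\mu(s/2)=1$. So $L_s$ is Lagrangian in $\C^3$, and the possible Maslov classes are exactly $\pm\mu$. In $L_l$ the loop $l/2$ is torsion in homology and reverses the orientation. Thus $L_l$ has no Lagrangian immersion to $\C^3$. It is Lagrangian in a toric threefold by Theorem \ref{toric}.
\end{exa}

\begin{exa}[Two-sided tori do not suffice]
Take the exterior of a hyperbolic link with two components. Glue its boundary tori to each other so that the result $L$ is non-orientable. The class $w_1(L)$ has an integer lift, so $L$ has Lagrangian immersions to $\C^3$. However, each $\Z^2\subset\pi_1(L)$ is conjugate into the group of the gluing torus, which is two-sided. By Theorem \ref{obstr}, $L$ is not Lagrangian in any uniruled 6-manifold.
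\end{exa}

\section{Proof of Theorem \ref{toric}: circle actions}\label{s-circle}
By Lemma \ref{l-action} the non-orientable case of (a) follows from (b). So let $L$ be oriented, with an effective circle action without fixed points. We realize $L$ as a small circle bundle around an isotropic surface. For trivial bundles this idea goes back to \cite{ALP}.

The quotient $\Sigma=L/S^1$ is an oriented orbifold surface with $k$ cone points, and $L$ is the unit circle bundle of the orbifold line bundle $E=L\times_{S^1}\C$. Near the $i$th cone point $E$ is the quotient of $\C\times\C$ by $\Z/a_i$ acting with weights $(1,b_i)$, where $\gcd(a_i,b_i)=1$. Let $Q_i$ be the quotient of $\C^3$ by $\Z/a_i$ acting with weights $(1,-1,b_i)$. It is an isolated toric singularity. The isotropic orbifold disk
\begin{equation}\label{disk}
\{z_2=\bar z_1,\ z_3=0\}\subset Q_i
\end{equation}
is a copy of $\Sigma$ near the cone point, and its symplectic normal bundle is $E$.

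\begin{lem}
There is a closed toric orbifold $X'$ whose singular points are $Q_1,\dots,Q_k$, which has a smooth fixed point, and whose smooth locus is simply connected.
\end{lem}
\begin{proof}
Start with a Delzant polytope $\Delta$ with vertices $v_0,v_1,\dots,v_k$, and possibly others. Let $C_i$ be the moment cone of $Q_i$. Its interior contains a basis of $\Z^3$. After applying an element of $GL_3(\Z)$ to $C_i$, we may thus assume that the three edge vectors of $\Delta$ at $v_i$ lie in the interior of $C_i$. Intersect $\Delta$ with $v_i'+C_i$, where $v'_i$ is an interior point close to $v_i$. This changes $\Delta$ only near $v_i$ and creates a vertex of type $Q_i$.

Resolve all other singularities by (T2). The cones of the fan corresponding to the $v_i'$ are not subdivided, as they are simplicial and their proper faces are smooth. The chart $\C^3$ at $v_0$ is open in the smooth locus and its complement has real codimension 2. Hence the smooth locus is simply connected.
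\end{proof}

\begin{lem}\label{l-iso}
After two toric blow-ups near the smooth fixed point, $X'$ contains an embedded isotropic copy of $\Sigma$ with symplectic normal bundle $E$, given by \eqref{disk} near the singular points.
\end{lem}
\begin{proof}
Let $P\subset\Sigma$ be the complement of small disks around the cone points. The models \eqref{disk} define a map near $\dd P$. Extend it to a map $u$ from $P$ to the smooth locus that misses the fixed point over $v_0$. Near $\dd P$ we have an isomorphism
\begin{equation}\label{iso}
(TP\otimes\C)\oplus E\cong u^*TX'.
\end{equation}
The obstruction to extending it over $P$ is one integer. It vanishes if we modify $u$ by a sphere with a suitable Chern number $N$. Put $S=\int_Pu^*\omega$.

Blow up the fixed point with a small size $\alpha$. Then blow up an invariant line of the exceptional plane with size $\beta\in(0,\alpha)$. This does not affect $u$. We gain spherical classes $\ell$ and $e$ in the smooth locus, with Chern numbers $2$ and $1$ and with areas $\alpha$ and $\beta$. Take the connected sum of $u$ with a sphere in the class $n\ell+(N-2n)e$. Now \eqref{iso} extends over $P$, and the area becomes $S+n\alpha+(N-2n)\beta$. It vanishes for
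\[
\beta=\frac{n\alpha+S}{2n-N},
\]
which lies in $(0,\alpha)$ for large $n$.

Theorem \ref{t-gl} gives an isotropic immersion of $\Sigma$ with normal bundle $E$. It is an embedding after a generic perturbation, as $2+2<6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{toric}(a) for orientable $L$]
Denote the blown-up orbifold by $X'$ again. By the isotropic neighborhood theorem, a neighborhood of $\Sigma$ is identified with a neighborhood of the zero section in $T^*\Sigma\oplus E$, with the form
\[
\omega=d\lambda_{can}+d(\rho\,\vartheta).
\]
Here $\rho$ is half of the squared norm on $E$, and $\vartheta$ is a connection form on $E$, flat near the cone points. Write $d\vartheta=\kappa$, where $\kappa$ is pulled back from $\Sigma$.

We have $c_1(X')|_\Sigma=c_1(E)$ over $\R$. Therefore a multiple of a Chern form of $X'$, corrected by an exact form, is a closed form $\eta$ on $X'$ that equals $\kappa$ near $\Sigma$. For small $r>0$ the form $\omega-r\eta$ is symplectic. The circle bundle $\{\rho=r\}\subset E$ is a copy of $L$, and it misses the singular points. The restriction of $\omega$ to it is $r\kappa$, so it is Lagrangian for $\omega-r\eta$.

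By (T1), $L$ is Lagrangian in the smooth locus of a toric orbifold with isolated singularities. Its moment image misses the singular vertices. We resolve them by (T2) away from $L$.
\end{proof}

\section{Proof of Theorems \ref{toric} and \ref{affine}: one-sided tori}\label{s-torus}
\subsection{The local model}
For $s\ge0$ let $M_s\subset\C^2$ be the image of the map
\[
(\rho,\theta)\mapsto\left(\sqrt2\,\rho\, e^{i\theta},\ \sqrt{\rho^2+s}\,e^{-2i\theta}\right),
\qquad \rho\in\R,\ \theta\in\R/2\pi\Z .
\]
The radial Liouville form $\lambda$ restricts to $-s\,d\theta$ on $M_s$. For $s>0$ this is an embedded Lagrangian M\"obius band, since $(\rho,\theta)$ and $(-\rho,\theta+\pi)$ have the same image. It is the band that appears in \cite{Mi} over a boundary point of momentum 2. The surface $M_0$ is a Schoen--Wolfson cone \cite{SW} over a Legendrian knot $K\subset S^3$.

The complex determinant of $(\dd_\rho,\dd_\theta)$ has phase $-ie^{-i\theta}$. Thus the $\theta$-circle has Maslov index $-2$. The knot $K$ is a $(1,-2)$ torus knot, so it is an unknot, and its rotation number is non-zero. By \cite{EF} it is a stabilization.

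Consider $T^*S^1\times\C^2$ with the Liouville form $p\,dq+\lambda$, and put $\Gamma=S^1\times\{0\}$. The complement of $\Gamma$ has a negative Liouville end, and $S^1\times M_0$ is the cone over a Legendrian torus in this end.

\begin{lem}\label{l-loose}
This Legendrian torus is loose.
\end{lem}
\begin{proof}
The Liouville flow identifies an open part of the contact boundary with $T^*S^1\times S^3$, with the contact form $p\,dq+\lambda|_{S^3}$. Our torus is $S^1\times K$. A contactomorphism between open parts of $S^3$ and $\R^3$ extends to the products with $T^*S^1$, by multiplying $p$ by its conformal factor. So we may assume that $K$ contains a standard stabilized arc. The coordinate $p$ is unbounded, hence the product chart is as large as we wish.
\end{proof}

\subsection{A singular Lagrangian}
Let $T\subset L$ be a one-sided torus, with a basis $c,f$ as in section 1.2. For Theorem \ref{affine} we choose the basis so that $\mu(c)=1$ and $\mu(f)=0$. Let $P$ be the complement of an open tubular neighborhood of $T$. Identify this neighborhood with a part of $S^1\times M_s$, so that $f$ is the first factor and $c^2$ is the reversed $\theta$-circle.

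For Theorem \ref{affine} put $X=\C^3$. For Theorem \ref{toric}(b) put $X=Y\times\C$, where $Y$ is the toric blow-up of $\C^2$ with two exceptional classes $E_1,E_2$ of areas $2$ and $1$. The spherical class $A=2E_2-E_1$ has
\begin{equation}\label{classA}
c_1(A)=1,\qquad\omega(A)=0.
\end{equation}
In both cases $X$ is simply connected and contains arbitrarily large balls outside of any compact set.

Take a Darboux ball $B\subset X$ and an embedded circle in $B$ that bounds zero symplectic area in $B$. Identify its neighborhood with a neighborhood of $\Gamma$ in $T^*S^1\times\C^2$. We choose the framing so that the loop $f\subset S^1\times M_0$ has Maslov index 0 in $B$.

\begin{lem}\label{l-sing}
There is a compact set $L_0\subset X$ which coincides with $S^1\times M_0$ near $\Gamma$, such that $L_0\sm\Gamma$ is an embedded Lagrangian diffeomorphic to the interior of $P$. In the case $X=\C^3$ its Maslov class is $\mu|_P$.
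\end{lem}
\begin{proof}
Map a collar of $\dd P$ to the cone. We extend this map to $P$ so that Theorem \ref{t-gl} applies. A primitive of $\omega$ on $B$ has zero periods on $\dd P$, by the choice of the circle and since $\lambda|_{M_0}=0$. Hence any extension with values in $B$ satisfies $[u^*\omega]=0$ in $H^2(P,\dd P;\R)$.

The differential trivializes $TP\otimes\C$ over $\dd P$. Since $SU(3)$ is 2-connected, only the determinant matters for extending this trivialization. The obstruction is a class $o\in H^2(P,\dd P;\Z)$.

Let $X=\C^3$. The Maslov class of the collar is $\mu|_{\dd P}$. So its phase map $\dd P\to\R\mathbb P^1$ extends to a map $P\to\R\mathbb P^1$ in the class $\mu|_P$. The pull-back of the tautological line is $\det TP$, because $\mu$ lifts $w_1$. As $\dd P$ is connected, this identification can be matched with the given one on $\dd P$. This extends the trivialization, with Maslov class $\mu|_P$.

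Let $X=Y\times\C$. Since $\dim P=3$, the class $o$ is pulled back from the generator by a map $P/\dd P\to S^2$. Compose it with a sphere in the class $A$, and connect the result to the collar inside $B$. By \eqref{classA} the resulting map $u$ still has $[u^*\omega]=0$, and the isomorphism $TP\otimes\C\cong u^*TX$ now extends over $P$.

In both cases Theorem \ref{t-gl} gives a Lagrangian immersion of $P$. Generically it misses $\Gamma$. Together with the cone it gives a proper self-transverse immersion to the simply connected manifold $X\sm\Gamma$.

The number of double points can be made even. Indeed, $S^3$ has a totally real embedding to $\C^3$ \cite{AR}. By Theorem \ref{t-gl} it has a Lagrangian immersion with an even number of double points. Place a small copy of this sphere so that it meets $P$ transversely, necessarily in an even number of points, and perform the Lagrangian surgery at one of them. This changes the parity, and changes neither $P$ nor its Maslov class.

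It remains to apply Lemma \ref{l-loose} and Theorem \ref{t-em}.
\end{proof}

\subsection{Smoothing}
\begin{proof}[Proof of Theorem \ref{toric}(b) and Theorem \ref{affine}]
In the toric case $L_0$ lies in a compact part of $Y\times\C$. So we may replace $X$ by a sufficiently large toric compactification $(\cp^2\#2\overline{\cp^2})\times\cp^1$. Regard $P$ as a compact part of $L_0\sm\Gamma$ whose collar lies in the cone.

We need a closed 2-form $\eta$ on $X$ and a 1-form $\nu$ on $P$ such that $\eta=0$ near the cone, $d\nu=\eta|_P$, and $\nu=-2\,d\theta$ on the collar. For $X=\C^3$ take $\eta=0$ and let $\nu$ be a closed form representing $2\pi\mu$. In the toric case choose a unitary connection on $(\det_\C TX)^{\otimes2}$ which is the trivial connection of the model near the cone. This bundle has a canonical unit section $\sigma$ over any Lagrangian. Let $i\eta$ be the curvature, and define $\nu$ by $\nabla\sigma=i\nu\sigma$.

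Take a Weinstein neighborhood of $P$, with projection $\pi$. The form $\eta-\pi^*d\nu$ vanishes on $P$, and vanishes identically over the collar. By the fiberwise Poincar\'e lemma we may change $\eta$ by an exact form so that $\eta=\pi^*d\nu$ near $P$, keeping $\eta=0$ near the cone. For small $s>0$ put
\[
\omega_s=\omega-\tfrac s2\,\eta .
\]
Near $P$ we have $\omega_s=d(\lambda_{can}-\frac s2\pi^*\nu)$. So the graph of $\frac s2\nu$ is Lagrangian for $\omega_s$.

Over the collar this is the graph of $-s\,d\theta$. There $S^1\times M_s$ is also the graph of a closed form of size $O(s)$. The periods of the two forms agree, since $\lambda|_{M_s}=-s\,d\theta$. Their difference is thus the differential of a function of size $O(s)$. Cutting off this function, we join the graph over $P$ to the central part of $S^1\times M_s$.

For small $s$ the result is an embedded copy of $L$, Lagrangian for $\omega_s$. In the toric case we conclude by (T1). For $X=\C^3$ we have $\omega_s=\omega$. The Maslov class agrees with $\mu$ on $P$ and near $T$, hence on $L$.
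\end{proof}

\section{More background material: closed geodesics and punctured curves}
\subsection{Families of closed geodesics}
Let $L$ be a closed 3-manifold of non-positive curvature which is not Seifert, and let $\tilde L$ be its universal cover. For a non-trivial $g\in\pi_1(L)$ denote by $\Min(g)\subset\tilde L$ the union of the axes of $g$, and by $Z(g)$ the centralizer. The following facts are standard, see \cite[Chapter II.6]{BH} and \cite{Rua}.

The set $\Min(g)$ is closed and convex, and it splits as a product whose lines are the axes. The group $Z(g)$ acts on it cocompactly. This group has a finite index subgroup of the form $\langle g\rangle\times H$. Thus $Z(g)$ is either infinite cyclic, or contains a subgroup $\Z^2$ that contains $g$.

The {\em holonomy} of $g$ is the element of $O(2)$ by which $g$ acts on the parallel normal fields of an axis. If the holonomy is trivial then $g$ preserves every line parallel to its axis. Call $g$ {\em saturated} if $\Min(g^m)=\Min(g)$ for all $m\ge1$. Every element has a saturated power. Indeed, either some power has trivial holonomy, or all powers have a single axis.

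As the action on $\tilde L$ is free, an element is determined by an oriented axis and its translation length. Hence any element that maps one oriented axis of $g$ to another lies in $Z(g)$.

\begin{lem}\label{l-phi}
Let $g$ be saturated. There is a smooth function $\varphi$ on $\hat L=\tilde L/Z(g)$ with $\Delta\varphi>0$ and with the following property. Let $k\in Z(g)$ share an oriented axis with $g$, and let $V\ne0$ be a vector normal to this axis. Then $\Hess\varphi(V,V)>0$ in each of the two cases below.
\begin{itemize}
\item[(1)] The group $Z(k)$ is cyclic.
\item[(2)] The vector $V$ is orthogonal to all vectors fixed by the holonomy of $k$.
\end{itemize}
\end{lem}
\begin{proof}
The squared distance to a geodesic is smooth and convex, and its Laplacian is positive. By the second variation formula its Hessian is at least $2|V|^2$ on vectors $V$ normal to a parallel geodesic. If $Z(g)$ is cyclic we take the squared distance to an axis of its generator.

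Suppose that $Z(g)$ is not cyclic. Note that $k$ and $g$ have a common power, so $\Min(k)\subset\Min(g)$. If $k$ has trivial holonomy then $\Min(k)=\Min(g)$ and $Z(k)=Z(g)$, and neither case occurs. Call $k$ {\em special} if its holonomy is non-trivial. There are two possibilities for a special $k$.
\begin{itemize}
\item The group $Z(k)$ is cyclic, and $\Min(k)$ is a line or a flat strip. We let $S_k$ be an axis of the generator of $Z(k)$.
\item The group $Z(k)$ is not cyclic, the holonomy is a reflection, and $\Min(k)$ is a flat plane whose sides are exchanged by $k$. We let $S_k$ be this plane.
\end{itemize}

The sets $\Min(k)$ for special $k$ are pairwise equal or disjoint. Indeed, if two of them meet then they share an axis, and the stabilizer of this axis is cyclic. So the two holonomies are both rotations, and both sets equal the axis, or they are the same reflection, and the sets again coincide. The stabilizer of $\Min(k)$ in $Z(g)$ is $Z(k)$.

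By cocompactness, the images of these sets in $\hat L$ form a finite disjoint union $K$ of circles, compact surfaces with boundary, and closed one-sided surfaces. Hence $\hat L\sm K$ is connected. By (D1), $\hat L$ is not compact.

Define $\varphi_1$ near $K$ as $\dist^2(\cdot,S_k)$ near the image of $\Min(k)$. It has the required properties near $K$. Choose a positive function on $\hat L$ that equals $\Delta\varphi_1$ near $K$, and write it as $\Delta\varphi_2$. This is possible since $\hat L$ is not compact. Then $\varphi_1-\varphi_2$ is harmonic near $K$. The complement of $K$ has no relatively compact components. By the Lax--Malgrange approximation theorem \cite{Ma}, $\varphi_1-\varphi_2$ is $C^2$-approximated on $K$ by a harmonic function $h$ on $\hat L$. We put $\varphi=\varphi_2+h$.
\end{proof}

A non-degenerate closed Reeb orbit $\gamma$ on a fiberwise starshaped hypersurface in $T^*L$ has an index $|\gamma|\in\Z$. It is the Conley--Zehnder index taken relative to the vertical Lagrangian distribution. For a closed geodesic it equals the Morse index, see \cite[Section 2]{CM}.

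\begin{lem}\label{l-reeb}
For any $\Lambda>0$ there are hypersurfaces, arbitrarily close to the unit cotangent bundle, whose closed Reeb orbits of action at most $\Lambda$ are non-degenerate and have the following properties.
\begin{itemize}
\item[(i)] We have $|\gamma|\in\{0,1\}$.
\item[(ii)] We have $|\gamma^m|=|\gamma|$ whenever $\gamma^m$ has action at most $\Lambda$.
\item[(iii)] If $|\gamma|=1$ then the class of $\gamma$ lies in a subgroup $\Z^2\subset\pi_1(L)$.
\end{itemize}
\end{lem}
\begin{proof}
For a saturated $g$, the unit tangent vectors of the oriented axes of $g$ form a compact set $F$ in the unit tangent bundle of $\hat L$. A neighborhood of $F$ embeds in the unit tangent bundle of $L$. Two such families are equal or disjoint there, and finitely many of them contain all closed geodesics of length at most $\Lambda+1$.

Denote the metric by $\mathsf g$. For each of these families take $\varphi$ from Lemma \ref{l-phi}, and a metric
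\[
\mathsf g_\epsilon=e^{2\epsilon\varphi}\mathsf g+O(\epsilon^2)
\]
on $\hat L$ whose closed geodesics near $F$ are non-degenerate. Such metrics exist by the bumpy metric theorem \cite{An}. Using fixed cut-off functions, deform the unit cotangent bundle of $L$ so that near each $F$ it becomes that of $\mathsf g_\epsilon$. Different families may pass through the same points of $L$, but they are disjoint in the unit cotangent bundle, so there is no conflict. For small $\epsilon$ every closed orbit of action at most $\Lambda$ lies near some $F$. It is thus a closed geodesic of the corresponding $\mathsf g_\epsilon$.

Suppose that one of the three properties fails for a sequence $\epsilon\to0$. Passing to a subsequence, the offending geodesics $\gamma_\epsilon$ converge to a closed geodesic $\gamma$ of $\mathsf g$ in one family, with class $k\in Z(g)$. Let $\tau$ denote the unit tangent vector. Since $\mathsf g$ has non-positive curvature, the formula for the curvature of a conformal metric bounds the index form of $\gamma_\epsilon$, or of its iterate, as follows:
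\begin{align*}
I(V)\ge{}&\int|V'|^2+\epsilon\int\left(\Hess\varphi(V,V)+\Hess\varphi(\tau,\tau)|V|^2\right)\\
&-O(\epsilon^2)\int|V|^2 .
\end{align*}
Let $V_\epsilon$ be normal fields of unit $L^2$-norm with $I(V_\epsilon)\le0$. Then $\int|V_\epsilon'|^2=O(\epsilon)$, so a subsequence converges uniformly to a non-zero parallel field $V$. The integral of $\Hess\varphi(\tau,\tau)$ over a closed geodesic is zero. Dividing by $\epsilon$ we get
\begin{equation}\label{neg}
\int\Hess\varphi(V,V)\le0 .
\end{equation}

If (i) fails then we get two orthogonal parallel fields of the same length satisfying \eqref{neg}. Adding the two inequalities gives $\int_\gamma\Delta\varphi\le0$, which is false.

Suppose that (ii) fails; we may assume that $m$ is fixed. The fields along $\gamma_\epsilon^m$ split, orthogonally with respect to $I$, into those invariant under $\Z/m$ and those with zero average. The first summand has index $|\gamma_\epsilon|$, so $I$ takes a negative value on the second. The limit $V$ is then orthogonal to the vectors fixed by the holonomy of $k$. Now \eqref{neg} contradicts case (2) of Lemma \ref{l-phi}.

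If (iii) fails then $Z(k)$ is cyclic, and \eqref{neg} contradicts case (1).
\end{proof}

\subsection{Neck-stretching}
Let $L\subset X$ be a Lagrangian in a closed symplectic 6-manifold. Stretch the neck along a starshaped hypersurface in a Weinstein neighborhood. Holomorphic spheres in a class $A$ converge to a building of genus 0 \cite{BEHWZ,CM}. Its components form a tree. They lie in the bottom level $T^*L$, in the neck levels, or in the top level $X\sm L$. All Reeb orbits involved have action at most $\omega(A)$.

A top component $u$ compactifies to a surface with boundary on $L$, and so has a Maslov index $\mu(u)$. For a closed component it is twice the Chern number. These indices add up to $2c_1(A)$. In dimension 6 the Fredholm indices of the components of the three kinds are
\begin{equation}\label{ind}
\sum|\gamma^+|,\qquad \sum|\gamma^+|-\sum|\gamma^-|,\qquad \mu(u)-\sum|\gamma^-|,
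\end{equation}
where $\gamma^+$ and $\gamma^-$ run over the positive and negative punctures \cite{CM}. Every non-constant component is a branched cover of a simple curve. For generic almost complex structures the simple curves are regular, and their evaluation maps are transverse to any given cycles \cite{We}. We use no transversality for multiple covers.

\section{Proof of Theorem \ref{obstr}}\label{s-obstr}
Take a non-zero Gromov--Witten invariant of $X$ in a class $A\neq0$ with a point insertion. By the divisor and fundamental class axioms, we may assume that the other insertions have degree 4 or 6. Represent them by disjoint surfaces and points $Z_1,\dots,Z_r$ that miss $L$. Put $n_j=2$ if $Z_j$ is a surface and $n_j=4$ if it is a point. The dimension formula reads
\begin{equation}\label{dim}
2c_1(A)=4+\sum n_j.
\end{equation}

Rescale the metric of $L$ so that its cotangent disk bundle of radius 2 embeds to $X\sm\bigcup Z_j$. Apply Lemma \ref{l-reeb} with $\Lambda=\omega(A)$, and stretch the neck along the resulting hypersurface. We get a building in the class $A$ that meets all $Z_j$ and a fixed point $p\in L$.

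Call a puncture {\em active} if its orbit has index 1. By Lemma \ref{l-reeb}(ii), a puncture of a multiple cover is active exactly when the underlying puncture of the simple curve is active.

A non-constant bottom component $v$ passes through $p$. Its underlying simple curve has index at least 4. By \eqref{ind} and Lemma \ref{l-reeb}(i), this curve has at least four active punctures, and therefore so does $v$. Choose four of them, $\gamma_1,\dots,\gamma_4$. The orbit $\gamma_i$ cuts off a part $D_i$ of the building that does not contain $v$. Since the genus is 0, the parts $D_i$ are disjoint, and each of them glues up to a disk with boundary $\gamma_i$.

\begin{lem}
Each $D_i$ contains a top component with an active puncture.
\end{lem}
\begin{proof}
Consider a neck component with an active negative puncture. Its underlying simple curve has non-negative index. By \eqref{ind} this curve has an active positive puncture, and so does the component itself. Starting from $\gamma_i$, we can thus climb along active punctures to the top level. We stay in $D_i$, since the building is a tree.
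\end{proof}

Assign each $Z_j$ to one non-constant top component that meets it. For a top component $u$ let $n(u)$ be the sum of $n_j$ over the cycles assigned to it. Put $\delta(u)=1$ if $u$ has an active puncture, and $\delta(u)=0$ otherwise. If $u$ is a $d$-fold cover of a simple curve $u'$, then regularity of $u'$ and \eqref{ind} give
\begin{equation}\label{each}
\mu(u)=d\,\mu(u')\ge\mu(u')\ge n(u)+\delta(u).
\end{equation}

Add these inequalities over all top components and compare with \eqref{dim}. We get $\sum\delta(u)\le4$. By the lemma each of the four disks contributes at least 1 to this sum. Hence each contributes exactly 1, and all inequalities \eqref{each} are equalities. Therefore
\begin{equation}\label{odd}
\mu(D_i)=1+\sum_{u\subset D_i}n(u).
\end{equation}
This number is odd, so $\gamma_i$ reverses the orientation of $L$. By Lemma \ref{l-reeb}(iii) its class lies in a subgroup $\Z^2$. This proves the first statement.

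Now let $L\subset\C^3$, with Maslov class $\mu_L$. Embed a large ball containing $L$ to $X=S^2\times T^4$, away from the divisor $H=\{\infty\}\times T^4$. Let $A$ be the class of $S^2$. Its invariant with a single point insertion is 1, so there are no cycles $Z_j$.

We keep $H$ holomorphic. This does not affect the genericity assumptions, since $H$ is disjoint from the neck and contains no holomorphic spheres. All components meet $H$ non-negatively, and $A\cdot H=1$. So at least three of the disks $D_i$ have $D_i\cdot H=0$. The class $c_1(X)$ is dual to $2H$, hence for such a disk $\mu(D_i)=\pm\mu_L(\gamma_i)$. By \eqref{odd} we get $\mu_L(\gamma_i)=\pm1$. Thus $\mu_L$ is onto on a subgroup $\Z^2$ containing $\gamma_i$. \qed

\medskip
Theorem \ref{main} leaves three kinds of manifolds undecided. For connected sums in $\C^3$ see the recent work \cite{Li}. The other two kinds are the subject of the following questions.

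\begin{que}
Does Theorem \ref{obstr} hold for the graph manifolds that are not Seifert and have no metric of non-positive curvature?
\end{que}

\begin{que}
What replaces condition (iii) of Theorem \ref{main} in the presence of Klein bottles? For instance, is every orientable Seifert manifold with a non-orientable base Lagrangian in a toric threefold? By Theorem \ref{toric} it has a double cover that is.
\end{que}

\end{document}
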